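\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Nns}{N_{\rm ns}}
\newcommand{\Prho}{\mathbb{P}\bar{\rho}_{E,p}}
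\newcommand{\one}{\mathbf{1}}

\title[Residual Galois representations of $\Q$-curves]{Residual Galois representations of $\Q$-curves and the normaliser of a non-split Cartan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Le Fourn and Lemos proved that, for $p$ large, the mod $p$ Galois representation of an elliptic curve over $\Q$ without complex multiplication is either surjective or has image equal to the full normaliser of a non-split Cartan subgroup. We extend this dichotomy to all $\Q$-curves, over all number fields, with an absolute constant. If $E$ is a central $\Q$-curve of degree $N$ without complex multiplication, $p\geq 13$ is a prime not dividing $N$, and $Np$ exceeds an effective absolute constant, then the image of the projective mod $p$ representation of $\Gal(\Qb/\Q)$ attached to $E$ contains $\PSL_2(\F_p)$ or is the full normaliser of a non-split Cartan subgroup. Hence, outside finitely many isogeny classes, the dichotomy holds for every $p\geq 17$ not dividing $N$, and $17$ cannot be lowered.
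\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and write $G_\Q:=\Gal(\Qb/\Q)$. Serre~\cite{ser72} proved that the representation $\bar\rho_{E,p}:G_\Q\to\GL(E[p])$ is surjective for all large primes $p$, and asked whether ``large'' can be made independent of $E$. The following dichotomy, which builds on~\cite{maz78,ser81,bp,bpr}, was obtained by Le Fourn and Lemos for $p>1.4\times10^7$ and completed by Furio and Lombardo.

\begin{thm}[\cite{ll,fl}]\label{soa}
If $E/\Q$ has no complex multiplication and $p>37$, then the image of $\bar\rho_{E,p}$ is either $\GL(E[p])$ or the full normaliser of a non-split Cartan subgroup.
\end{thm}

Elliptic curves over $\Q$ are not the only ones that give rise to representations of $G_\Q$. A \emph{$\Q$-curve} is an elliptic curve over $\Qb$ which is isogenous to each of its Galois conjugates. A $\Q$-curve without complex multiplication has a squarefree \emph{degree} $N$, and is isogenous to a \emph{central} one~\cite{elk}. For $E$ central and $p\nmid N$ there is a projective representation
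\[
\Prho:G_\Q\longrightarrow\PGL(E[p])\cong\PGL_2(\F_p).
\]
The definitions are recalled in Section~\ref{sec:curves}. A curve over $\Q$ is central of degree $1$, and $\Prho$ is then the projectivisation of $\bar\rho_{E,p}$.

Our main result is that the dichotomy holds for all $\Q$-curves at once.

\begin{thm}\label{main}
There is an effectively computable absolute constant $C$ with the following property. Let $E$ be a central $\Q$-curve of degree $N$ without complex multiplication, and let $p\geq 13$ be a prime not dividing $N$. If $Np>C$, then the image of $\Prho$ either contains $\PSL_2(\F_p)$ or \emph{is} the normaliser of a non-split Cartan subgroup of $\PGL_2(\F_p)$.
\end{thm}

The constant depends neither on the field of definition of $E$, nor on the degree of that field, nor on $N$. In the first alternative one cannot ask for surjectivity, because $\PSL_2(\F_p)$ itself occurs~\cite{shih}. For $N=1$ we recover Theorem~\ref{soa} for large $p$, since the index $3$ subgroup excluded in~\cite{ll} contains the scalars. We have not computed $C$, and for $N=1$ the explicit range of~\cite{fl} is of course better. We stress that the full normaliser is not ruled out here, so Theorem~\ref{main} does not answer Serre's question.

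Earlier results on $\Prho$ for $N>1$ mostly concern quadratic fields. Ellenberg~\cite{ell} showed, under suitable hypotheses, that non-surjectivity forces potentially good reduction. Le Fourn~\cite{lf} proved surjectivity for $\Q$-curves of degree $N>1$ over an imaginary quadratic field, for $p$ beyond a bound depending on the field, and Lemos~\cite{lem} treated certain small degrees. Hashimoto, Keller and Le Fourn~\cite{hkl} obtained integrality results for rational points of $X_0^*(m)$, the quotient of $X_0(m)$ by all Atkin--Lehner involutions, when $m$ is not squarefree. To our knowledge, even the exclusion of Borel subgroups and of normalisers of split Cartan subgroups is new in the generality of Theorem~\ref{main}. Finally, a positive answer to Serre's question over number fields has just been announced by Alp\"oge, so far without proofs (see~\cite[\S1.4]{tur}). The announced bound grows with the degree of the field, and we do not use it.

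Theorem~\ref{main} gives the optimal range of primes, up to finitely many exceptions.

\begin{corol}\label{finite}
Outside a finite set of isogeny classes over $\Qb$, every central $\Q$-curve without complex multiplication satisfies the conclusion of Theorem~\ref{main} for every prime $p\geq17$ not dividing its degree.
\end{corol}

This is false for $p=13$, as $X_0(13)\cong\mathbb P^1_\Q$. We also obtain a case of the conjecture of Elkies~\cite{elk} that $X_0^*(m)(\Q)$ consists of cusps and CM points for all large $m$.

\begin{corol}\label{elkies}
There is a constant $m_0$ such that, if $m>m_0$ and some prime $p\geq17$ occurs in $m$ with a positive even exponent, then every rational point of $X_0^*(m)$ is a cusp or a CM point.
\end{corol}

\subsection{Plan of the proof of Theorem~\ref{main}}
A counterexample defines a rational point $P$ on a modular curve of some level $U\subset\PGL_2(\A_f)$. The N\'eron--Tate pairing of $P$ with its Hecke translates defines a positive definite function $c$ on $\PGL_2(\A_f)$, equal to $1$ on $U$. We show that $c$ would have two incompatible properties.

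First, $c$ is almost non-positive outside $U$ (Section~\ref{sec:heights}). This is a version of Mumford's inequality~\cite{mum} which is uniform in the level, combined with the lower bound for the height of $P$ given by isogeny theorems. Second, by the theorem of Kolyvagin and Logachev, $c$ only involves newforms whose $L$-function vanishes at the centre. The functional equation of Godement and Jacquet turns this into a linear identity (Section~\ref{sec:identity}), and in Section~\ref{sec:image} we see that the contribution of $U$ to this identity cannot be cancelled. The negative values of $c$ are controlled by an amplifier, in the spirit of~\cite{is}. Mumford's inequality was combined with quotients of rank zero by Parent~\cite{par} to bound heights of quadratic points on $X_0(p)$, and unbalanced approximate functional equations were applied to $\Q$-curves in~\cite{ell,lf}.

One case escapes this argument: the normaliser of a split Cartan subgroup when $N\leq\sqrt p$. It is treated in Section~\ref{sec:runge} by the method of Momose~\cite{mom} and of Bilu and Parent~\cite{bp}.

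\section{Modular curves attached to $\Q$-curves}\label{sec:curves}

Let $E$ be a $\Q$-curve without complex multiplication. For $\sigma\in G_\Q$ choose an isogeny $\mu_\sigma:{}^\sigma E\to E$. Then $x\mapsto\mu_\sigma(\sigma x)$ is an automorphism of the rational adelic Tate module of $E$, well defined up to $\Q^\times$. This gives a continuous homomorphism $\rho:G_\Q\to\PGL_2(\A_f)$, and so an action of $G_\Q$ on the Bruhat--Tits tree at each prime $\ell$. For almost all $\ell$ the vertex $T_\ell E$ is fixed. If no vertex is fixed, there is a unique stable edge. The \emph{degree} $N$ is the product of the primes at which no vertex is fixed. We call $E$ \emph{central} if $T_\ell E$ is a fixed vertex for $\ell\nmid N$, and an endpoint of the stable edge for $\ell\mid N$. For $p\nmid N$, the representation $\Prho$ is then the reduction of the $p$-component of $\rho$.

The endpoints of the stable edges give curves $E_m$, for $m\mid N$, with $E_m$ related to $E=E_1$ by an isogeny of degree $m$. They are permuted by $G_\Q$. The subgroup fixing all endpoints has index at most $2^{\omega(N)}$, and over its fixed field $K$ the curve $E$ has a model with a rational cyclic isogeny of degree $N$.

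From now on, suppose that $p\geq13$, that $p\nmid N$, and that $(E,p)$ violates the conclusion of Theorem~\ref{main}. Put
\[
M:=Np,\qquad G:=\PGL_2(\F_p).
\]
We shall reach a contradiction when $M$ is large. We write $a\preceq b$, or $a=O^*(b)$ for the absolute value, if $a\ll_\varepsilon M^\varepsilon b$ for every $\varepsilon>0$. For instance $2^{\omega(N)}\preceq1$. The symbol $o(\cdot)$ refers to $M\to\infty$. All estimates are effective and uniform in $E$, $N$ and $p$.

Let $\Nns\subset G$ be the normaliser of a non-split Cartan subgroup, which is dihedral of order $2(p+1)$. By Dickson's classification, the image of $\Prho$ lies in a group $H$ of one of three types:
\begin{itemize}
\item[(B)] a Borel subgroup;
\item[(S)] the normaliser of a split Cartan subgroup;
\item[(N)] a proper subgroup of $\Nns$, or a group isomorphic to $A_4$, $S_4$ or $A_5$.
\end{itemize}
Set $r:=1$ in case (B) and $r:=p$ otherwise. Define $U=\prod U_\ell\subset\PGL_2(\A_f)$ as follows. For $\ell\mid N$, $U_\ell$ is the stabiliser of the stable edge; $U_p$ is the preimage of $H$ in $\PGL_2(\Z_p)$; and $U_\ell=\PGL_2(\Z_\ell)$ for the other primes. Then $\rho(G_\Q)\subseteq U$.

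Let $X=X_U$ be the compactified modular curve over $\Q$ of level $U$. Its non-cuspidal geometric points classify elliptic curves up to isogeny, together with a $U$-orbit of bases of the rational adelic Tate module taken up to scalars. Thus $E$ defines a point $P\in X(\Q)$. The curve $X$ is connected and has a rational point, so it is geometrically connected. Hence $X(\C)=\Gamma\backslash\Hcal^*$, where $\Gamma:=U\cap\PGL_2^+(\Q)$. Since $E$ has no complex multiplication,
\begin{equation}\label{free}
\text{$P$ does not occur in its Hecke translate by $UgU$ when $g\notin U$.}
\end{equation}

We also use the auxiliary curve $Y$ attached to $\Gamma\cap\Gamma(15)$, which has no elliptic points. Let $\pi:Y\to X$ be the projection, and put
\[
d:=\deg\pi\preceq1,\qquad n:=\deg(j:Y\to\mathbb P^1),\qquad V:=n/d.
\]
For $x\in Y(\Qb)$ let $h(x)$ be the absolute logarithmic Weil height of $j(x)$. For $Q\in X(\Qb)$ let $h(Q)$ be the maximum of $h$ on $\pi^{-1}(Q)$. An isogeny of degree $m$ changes the height of the $j$-invariant by $O(\log 3m)$, see~\cite{paz}. In particular $h$ varies by $O(\log M)$ on each fibre of $\pi$.

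\begin{lem}\label{counts}
We have $N[G:H]\preceq V$, and in particular $rM\preceq V$. The set $Z$ of elliptic points of $X$ satisfies
\[
\sum_{z\in Z}(1+h(z))\preceq r\sqrt N.
\]
For $M$ large, the genus of $X$ satisfies $2g_X\geq V/7$.
\end{lem}

\begin{proof}
The group $\Gamma\cap\PSL_2(\Z)$ has index at most $2^{\omega(N)}$ in $\Gamma$. It is the intersection of $\Gamma_0(N)$ with the congruence group of level $p$ defined by $H$. This gives the first assertion. That group of level $p$ has two cusps in case (B), and all its cusps have width $p$ in the other cases. Hence $X$ has $O^*(V/M)$ cusps.

An elliptic element $\gamma\in\Gamma$ is represented by a primitive integral matrix whose determinant $m$ divides both $N$ and the trace. So either the trace is zero or $m\leq3$, and the discriminant of $\gamma$ is $-4m$, $-4$ or $-3$. A point fixed by $\gamma$ is given by an elliptic curve with this endomorphism, a $\gamma$-stable cyclic subgroup of order $N$, and a coset in $G/H$ fixed by $\gamma$. There are at most $3\cdot2^{\omega(N)}$ such subgroups, as $\gamma$ is not scalar modulo any odd prime. The reduction of $\gamma$ in $G$ is semisimple and non-trivial, so its centraliser has order at most $2(p+1)$. It therefore fixes at most $2(p+1)$ cosets, and at most two in case (B).

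There are $O^*(1)$ possible discriminants $D$ for the endomorphism ring, each squarefree up to a factor $4$, and $|D|\leq4N$. For each of them, summing over reduced forms $(a,b,c)$ gives $\sum(1+h(j))\ll\sum\sqrt{|D|}/a\preceq\sqrt N$. This proves the bound for $Z$. The Riemann--Hurwitz formula now gives $2g_X=V/6+o(V)$.
\end{proof}

\begin{lem}\label{isogeny}
We have $\sqrt{rM}\preceq h(P)$ for $M$ large.
\end{lem}

\begin{proof}
We use~\cite[Theorem 5.2]{lf}, which rests on~\cite{gr}. Let $E/K'$ be an elliptic curve without complex multiplication, with stable Faltings height $h_F(E)$. Let $\mathcal B$ and $\mathcal C$ be disjoint finite sets of primes at which the residual image lies in a Borel subgroup, respectively in the normaliser of a Cartan subgroup. The theorem states that
\[
\prod_{\ell\in\mathcal B}\ell\prod_{\ell\in\mathcal C}\frac{\ell^2}{4}\leq10^7[K':\Q]^2\bigl(\max(h_F(E),985)+4\log[K':\Q]+4|\mathcal C|\log2\bigr)^2.
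\]
Take $K'=K$, or, if $H$ is exceptional, an extension of $K$ of degree at most $60$ over which the image modulo $p$ is scalar. Put the prime factors of $N$ in $\mathcal B$. Put $p$ in $\mathcal B$ in case (B), and in $\mathcal C$ otherwise. As $[K':\Q]\preceq1$ and $h_F(E)\ll 1+h(P)$, the lemma follows.
\end{proof}

\section{Heights of Hecke translates}\label{sec:heights}

By the Manin--Drinfeld theorem, a point $x$ of $X$ or $Y$ defines a class $x-(\text{cusp})$ in the jacobian tensored with $\R$ which does not depend on the cusp. We extend this to divisors by linearity. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the N\'eron--Tate pairing and norm of these classes. The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{green}
Let $x,y\in Y(\Qb)$ be distinct, and let $K_X$ be a canonical divisor of $X$. Then
\begin{enumerate}
\item $\langle x,y\rangle\leq\bigl(h(x)+h(y)+O(\log M)\bigr)/n$;
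\item $|x|^2\ll h(x)+\log M$;
\item $|\pi(x)|^2+\langle K_X,\pi(x)\rangle=(2g_X/V)\,h(x)+O(d\log M)$.
\end{enumerate}
\end{lem}

By the projection formula, (1) and (2) give, for distinct $Q,Q'\in X(\Qb)$,
\begin{equation}\label{mumford}
\langle Q,Q'\rangle\preceq\frac{1+h(Q)+h(Q')}{V},\qquad |Q|^2\preceq1+h(Q).
\end{equation}
The first of these is only an upper bound: the pairing may be very negative.

Let $\mathcal V$ be the direct limit under pull-back of the spaces $\Pic^0(X_{U'})(\Q)\otimes\R$, where $U'$ runs over the compact open subgroups of $\PGL_2(\A_f)$. The N\'eron--Tate pairings, multiplied by $\operatorname{vol}(U')/\operatorname{vol}(U)$, define an inner product on $\mathcal V$ which is invariant under $\PGL_2(\A_f)$.

For $x\in\GL_2(\A_f)$ put $\nu(x):=|\det x|^{-1}\in\Q_{>0}$. For $g\in\PGL_2(\A_f)$ let $\|g\|$ be the least value of $\nu$ on the lifts of $g$ to $M_2(\widehat\Z)$.

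\begin{prop}\label{negative}
For $M$ large we have $|P|\neq0$. Let $v:=P/|P|\in\mathcal V$ and $c(g):=\langle gv,v\rangle$. Then $|c|\leq1$, $c=1$ on $U$, and
\[
c(g)\leq O^*\bigl(V^{-1}\log(3\|g\|)\bigr)\qquad\text{for }g\notin U.
\]
\end{prop}

\begin{proof}
Write $h:=h(P)$. The canonical class of $Y$ is supported on the cusps, up to torsion. So, modulo cusps and torsion, $K_X=-\sum_{z\in Z}(1-1/e_z)z$, where $e_z$ is the order of the elliptic point $z$. By~\eqref{mumford} and Lemmas~\ref{counts} and~\ref{isogeny},
\[
|K_X|^2\preceq\Bigl(1+\frac{\#Z}{V}\Bigr)\sum_{z\in Z}(1+h(z))\preceq r\sqrt N\preceq h.
\]
As $h\geq M^{1/3}$, Lemma~\ref{green}(3) gives $|P|^2+|K_X||P|\geq h/8$. Hence $h\preceq|P|^2$.

Now $c(g)$ is the average of $\langle Q,P\rangle/|P|^2$ over the points $Q$ of the Hecke translate of $P$ by $UgU$. These points satisfy $h(Q)\leq h+O(\log(M\|g\|))$, and they differ from $P$ by~\eqref{free}. We conclude by~\eqref{mumford}.
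\end{proof}

\section{Quotients with finite Mordell--Weil group and a linear identity}\label{sec:identity}

Let $\Omega$ be the restricted product of the sets $\PGL_2(\Q_\ell)/U_\ell$ for $\ell\neq p$. The factor at $\ell$ is the set of vertices of the tree if $\ell\nmid N$, and the set of its edges if $\ell\mid N$. Give each factor its graph distance $\operatorname{dist}_\ell$, two edges being adjacent when they meet. Then $D(x,y):=\prod\ell^{\operatorname{dist}_\ell(x_\ell,y_\ell)}$ is a multiplicative metric on $\Omega$, and the group acts transitively on ordered pairs at a given distance.

In this section $m$ is always prime to $p$. A sphere of radius $m$ has $\psi(m)$ points, where $\psi$ is multiplicative and, for $k\geq1$,
\[
\psi(\ell^k)=\ell^k+\ell^{k-1}\quad(\ell\nmid N),\qquad\psi(\ell^k)=2\ell^k\quad(\ell\mid N).
\]
Let $S_m$ be the Hecke operator which sums over this sphere. It is self-adjoint and commutes with $\PGL_2(\Q_p)$.

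Let $\mathcal A$ be the set of positive integers prime to $p$ whose valuation at every $\ell\nmid N$ is even. For $B>0$ put
\[
w_B(m):=\sum_{a\in\mathcal A}\frac{e^{-2\pi am/B}}{am},\qquad w:=\sum_{a\in\mathcal A}\frac1a,\qquad\theta(B):=1-\frac{w_B(1)}{w}.
\]
Then $w_B(m)\leq w_B(1)/m$ and $0\leq\theta(B)\leq1$. Moreover $\theta(B)\ll B^{-1/4}\sum_{\mathcal A}a^{-3/4}\preceq B^{-1/4}$. For $g\in\PGL_2(\Q_p)$ define
\[
F_B(g):=\frac1w\sum_mw_B(m)\langle S_m\,gv,v\rangle.
\]
This function is bi-invariant under $U_p$, and $F_B(g^{-1})=F_B(g)$. We set $F_0:=0$ and $\theta(0):=1$.

\subsection{The identity}
Fourier transforms on $M_2(\Q_\ell)$ are taken with respect to the pairing $\tr(xy)$, an unramified additive character and the self-dual measure.

\begin{prop}\label{identity}
For every locally constant $\phi$ of compact support on $M_2(\Q_p)$ and every $A>0$,
\[
\int_{\GL_2(\Q_p)}\phi(g)\,F_{A/\nu(g)}(g)\,\frac{dg}{\nu(g)}=\int_{\GL_2(\Q_p)}\widehat\phi(g)\,F_{N/(A\nu(g))}(g)\,\frac{dg}{\nu(g)}.
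\]
\end{prop}

\begin{proof}
The representation $\mathcal V\otimes\C$ is a sum of finite parts of automorphic representations attached to newforms $f$ of weight $2$ and trivial character. The form $f$ occurs only if the associated abelian variety $A_f$ has infinitely many rational points (see~\cite[\S3.2]{yzz}). By Kolyvagin and Logachev~\cite{kl}, this forces $L(f,1)=0$. Thus $c$ is a finite sum of matrix coefficients of such representations.

For a Schwartz function $\Phi$ on $M_2(\A_f)$ and $\operatorname{Re}s>2$, put
\[
\Lambda(\Phi,s):=(2\pi)^{-s}\Gamma(s)\int_{\GL_2(\A_f)}\Phi(g)c(g)\nu(g)^{-s}\,dg.
\]
By~\cite[Theorems 3.3 and 13.8]{gj}, the integral is a finite sum of functions $L(f,s)$ multiplied by polynomials in finitely many $\ell^{\pm s}$, and
\[
\Lambda(\Phi,s)=-\Lambda(\widehat\Phi,2-s).
\]
The sign is the archimedean root number in weight $2$, and we have used $c(g^{-1})=c(g)$. In particular $\Lambda(\Phi,1)=0$. Integrate $\Lambda(\Phi,1+s)A^s/s$ along $\operatorname{Re}s=2$ and move the line to $\operatorname{Re}s=-2$. No pole is crossed, and Mellin inversion gives
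\begin{equation}\label{afe}
\int\Phi(g)c(g)e^{-2\pi\nu(g)/A}\frac{dg}{\nu(g)}=\int\widehat\Phi(g)c(g)e^{-2\pi A\nu(g)}\frac{dg}{\nu(g)}.
\end{equation}

Take $\Phi=\phi\otimes\bigotimes_{\ell\neq p}\one_{R_\ell}$, where $R_\ell=M_2(\Z_\ell)$ if $\ell\nmid N$, and $R_\ell$ is the Eichler order of the stable edge if $\ell\mid N$. In the second case let $\Pi_\ell$ be the usual antidiagonal generator of the radical of $R_\ell$. Its image lies in $U_\ell$, and the Fourier transform of $\one_{R_\ell}$ is $\ell^{-1}\one_{\Pi_\ell^{-1}R_\ell}$. By the Iwahori decomposition, the double cosets of $R_\ell^\times$ in $R_\ell\cap\GL_2(\Q_\ell)$ are represented by
\begin{equation}\label{iwahori}
\Pi_\ell^i,\qquad\Pi_\ell^i\operatorname{diag}(\ell^k,1),\qquad\Pi_\ell^i\operatorname{diag}(1,\ell^k)\qquad(i\geq0,\ k\geq1).
\end{equation}
So each edge at distance $k$ from the stable one comes from exactly one coset with $\nu=\ell^{k+i}$, for each $i\geq0$. Likewise, for $\ell\nmid N$, each vertex at distance $k$ comes from one coset with $\nu=\ell^{k+2i}$. Carrying out the integrations away from $p$ in~\eqref{afe} now gives the proposition.
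\end{proof}

\subsection{Two inequalities}
From now on a \emph{measure} is a positive measure $\tau$ of compact support on $\PGL_2(\Q_p)$. We write $\tau^*$ for its image under inversion, denote convolution by juxtaposition, and put
\[
F_B(\tau):=\int F_B\,d\tau,\qquad|\tau|:=\int\log(3\|g\|)\,d\tau(g).
\]
Note that $|\tau\tau'|\leq2|\tau||\tau'|$. From $|c|\leq1$ we get
\begin{equation}\label{trivial}
F_B(\tau)=O\bigl(e^{-1/B}|\tau|\bigr)\qquad(B\leq1).
\end{equation}

\begin{lem}\label{mono}
For $0\leq B'\leq B\leq M^3$ and every measure $\tau$,
\[
F_B(\tau)\leq F_{B'}(\tau)+\theta(B')\,\tau(U_p)+O^*(B|\tau|/V).
\]
\end{lem}

\begin{proof}
The difference $F_B(\tau)-F_{B'}(\tau)$ is the integral of $c$ against a positive measure on $\PGL_2(\A_f)$, which gives $U$ mass at most $\theta(B')\tau(U_p)$. Outside $U$ apply Proposition~\ref{negative}, using $\sum_m\psi(m)w_B(m)\log 3m\preceq B$.
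\end{proof}

Fix $\delta:=10^{-3}$, and put $A_0:=M^\delta$ and $F:=F_{A_0}$.

\begin{lem}\label{ampl}
For $M$ large and every measure $\alpha$, we have $F(\alpha^*\alpha)\geq-O(M^{1/10}|\alpha|^2/V)$. Moreover $F(1)\geq1/5-o(1)$.
\end{lem}

\begin{proof}
Put $T:=M^{2\delta}$ and $W:=T^{24}$. Let $\mathbf a:=\sum_{m\leq W}S_m/m$, and write $\mathbf a^2=\sum_m\kappa(m)S_m$. If $D(o,o')=m$, then
\[
\kappa(m)=\sum_{\substack{x\in\Omega\\D(o,x),\,D(o',x)\leq W}}\frac1{D(o,x)D(o',x)}.
\]
In particular $\kappa(1)=\Sigma(W)\geq1$, where $\Sigma(y):=\sum_{m\leq y}\psi(m)/m^2$. We claim that
\begin{equation}\label{kappa}
\kappa(m)\geq\frac{5\kappa(1)}{4m}\qquad(1<m\leq T).
\end{equation}

Choose a prime $\ell\mid m$, and let $o_1$ be obtained from $o$ by one step towards $o'$ in the factor at $\ell$. Every $x$ satisfies $D(o',x)\leq mD(o,x)$. If $D(o,x)=\ell D(o_1,x)$, then even $D(o',x)\leq mD(o,x)/\ell^2$. This last condition holds on at least half of each sphere centred at $o_1$. Therefore
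\[
\kappa(m)\geq\frac1m\Bigl(\Sigma(W/m)+\frac{\ell^2-1}{2\ell^2}\,\Sigma\bigl(W/(m\ell)\bigr)\Bigr)\geq\frac{11}{8m}\Sigma(T^{22}).
\]
We have $\psi(m)/m=\sum_{k\mid m}b(k)$, where $b$ is multiplicative and supported on squarefree integers prime to $p$, with $b(\ell)=1$ for $\ell\mid N$ and $b(\ell)=1/\ell$ otherwise. Since $\sum_{\ell\mid N}(\log\ell)/\ell\ll\log\log M$, it follows that for $y\geq1$
\[
\Sigma(y)=\Bigl(1-\frac1p\Bigr)\Bigl(\sum_k\frac{b(k)}k\Bigr)\bigl(\log y+O(\log\log M)\bigr).
\]
So $\Sigma(T^{22})/\Sigma(W)$ tends to $11/12>10/11$, and~\eqref{kappa} follows.

Put $c_m:=\langle S_m\alpha v,\alpha v\rangle$. By Proposition~\ref{negative} there is a positive $\eta\preceq|\alpha|^2/V$ such that $s_m:=\eta\psi(m)-c_m\geq0$ for $1<m\leq W^2$. We have $\sum\kappa(m)c_m=|\mathbf a\alpha v|^2\geq0$ and $\sum\kappa(m)\psi(m)\preceq W^2=M^{0.096}$. Together with~\eqref{kappa}, this gives
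\[
\sum_{1<m\leq T}\frac{s_m}m\leq\frac45c_1+O(M^{1/10}|\alpha|^2/V).
\]
The terms $m>T$ of $F(\alpha^*\alpha)$ contribute $O(M^{-10}|\alpha|^2)$. Using $w_{A_0}(m)\leq w_{A_0}(1)/m$, we obtain
\[
F(\alpha^*\alpha)\geq\frac{1-\theta(A_0)}5\,|\alpha v|^2-O(M^{1/10}|\alpha|^2/V),
\]
which contains both assertions.
\end{proof}

\section{The image of the residual Galois representation}\label{sec:image}

For $k\geq0$, let $\tau_k$ be the image in $\PGL_2(\Q_p)$ of the Haar measure on $\{x\in M_2(\Z_p):\nu(x)=p^k\}$, where $\GL_2(\Z_p)$ has volume $1$. Its mass is $\sigma_k:=1+p+\dots+p^k\leq2p^k$, and $\tau_k(U_p)\leq1/[G:H]$. As $\tau_0=\tau_0^*\tau_0$, Lemma~\ref{ampl} gives
\begin{equation}\label{tau0}
F(\tau_0)\geq-O(M^{1/10}/V).
\end{equation}

\subsection{Borel subgroups and normalisers of split Cartan subgroups}

\begin{prop}\label{BS}
For $M$ large, case {\rm(B)} does not occur, and case {\rm(S)} does not occur with $N>\sqrt p$.
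\end{prop}

\begin{proof}
Let $R\subset M_2(\Z_p)$ be the Eichler order preserving the line fixed by $H$ in case (B), and one of the two lines permuted by $H$ in case (S). Let $\Pi$ generate its radical. Let $I$ be the image of $R^\times$ in $\PGL_2(\Q_p)$, and $e$ the Haar probability measure on $I$. The group $U_p$ meets at most two cosets $gI$, each in a proportion $1/r$. We shall use $rM\preceq V$ repeatedly.

We first show that
\begin{equation}\label{Fe}
F(e)\geq1/(11r).
\end{equation}
In case (B) we have $F(e)=F(1)$, and this follows from Lemma~\ref{ampl}. In case (S), identify $G/H$ with the set of unordered pairs of distinct lines. The sum of $F$ over the $p$ pairs containing a given one of our two lines is $pF(e)$. On the pairs containing neither line, $F\leq O^*(A_0/V)$ by Lemma~\ref{mono} with $B'=0$. So
\[
[G:H]\,F(\tau_0)\leq2pF(e)-F(1)+O^*(A_0/N).
\]
As $N>M^{1/3}$, the left side is at least $-o(1)$ by~\eqref{tau0}. This gives~\eqref{Fe}.

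Suppose that a measure $\tau$ is right invariant under $I$ and gives each coset $gI$ mass at most $b$. Separating the cosets which meet $U_p$ from the others, we get
\begin{equation}\label{cosets}
F(\tau)\leq2bF(e)+O^*(A_0|\tau|/V).
\end{equation}

Let $t_k$ be the image of the Haar measure on $\{x\in R:\nu(x)=p^k\}$, normalised so that $t_0=e$. It is bi-invariant under $I$ and gives each coset mass $0$ or $1$. By~\eqref{iwahori} its total mass is $d_k:=1+2p+\dots+2p^k\leq\frac{13}6p^k$. Both $t_k$ and $\Pi t_k$ give $U_p$ mass at most $2/r$. Proposition~\ref{identity} with $\phi=\one_R$ and $A=A_0$ reads
\begin{equation}\label{idB}
\sum_{k\geq0}p^{-k}F_{A_0/p^k}(t_k)=\sum_{k\geq0}p^{-k}F_{M/(A_0p^k)}(\Pi t_k).
\end{equation}

On the right we apply Lemma~\ref{mono}. The error terms add up to $O^*(M/(A_0V))=o(1/r)$. For $k=0$ we take $B'=0$ and note that $\Pi t_0$ gives $U_p$ no mass. For $p^k>M^\delta$ we also take $B'=0$, and these $k$ contribute at most $o(1/r)$. For the remaining $k$ we take $B'=A_0$ and use~\eqref{cosets}. Hence the right side of~\eqref{idB} is at most
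\[
\frac2{p-1}F(e)+o(1/r)\leq\frac16F(e)+o(1/r).
\]

On the left, the terms with $p^k>M^{2\delta}$ are negligible by~\eqref{trivial}. In the others, Lemma~\ref{mono} lets us replace $F_{A_0/p^k}$ by $F$ in a lower bound, at a total cost of
\[
\frac2r\sum_kp^{-k}\theta(A_0/p^k)+O^*(A_0/V)=o(1/r).
\]
Apply Lemma~\ref{ampl} to $\alpha=\lambda e+\lambda^{-1}t_k$, where $\lambda^4=2d_k$, and apply~\eqref{cosets} to $t_k^*t_k$ with $b=d_k$. This gives
\[
F(t_k)\geq-\sqrt{2d_k}\,F(e)-O(M^{1/5}/V)\qquad(p^k\leq M^{2\delta}).
\]
Since $p\geq13$,
\[
\sum_{k\geq1}p^{-k}\sqrt{2d_k}\leq\frac{\sqrt{13/3}}{\sqrt{13}-1}<\frac45.
\]
So the left side of~\eqref{idB} is at least $F(e)/5-o(1/r)$. It follows that $F(e)\leq o(1/r)$, contradicting~\eqref{Fe}.
\end{proof}

\subsection{Proper subgroups of the normaliser of a non-split Cartan}
In case (N) we have $|H|\leq\max(60,p+1)$. When $H$ is large we need Proposition~\ref{identity} for values of $A$ beyond the reach of Lemma~\ref{ampl}. A second application of the proposition bridges the gap.

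\begin{lem}\label{tail}
If $H\subseteq\Nns$ and $A_0\leq A\leq A_1:=Np^2/A_0$, then
\[
F_A(1)\geq F(1)-O(p^{-2})-o(1).
\]
\end{lem}

\begin{proof}
Let $\mathcal O\subset M_2(\Z_p)$ be the preimage of the Cartan subalgebra $\F_{p^2}\subset M_2(\F_p)$. Let $s\in\GL_2(\Z_p)$ lift an element of $\Nns$ outside the Cartan subgroup. The subspaces $\F_{p^2}$ and $s\F_{p^2}$ are orthogonal complements for the trace form. So $\phi:=\one_{\mathcal O}+\one_{s\mathcal O}$ satisfies $\widehat\phi(x)=p^{-2}\phi(px)$.

The function $\phi$ equals $1$ on the preimage of $\Nns$ in $\GL_2(\Z_p)$, equals $2$ on $pM_2(\Z_p)$, and vanishes elsewhere. Put $F':=F_{A_1}-F_{A_0}$. Proposition~\ref{identity} at $A_0$ says that
\[
F'(1)+\sum_{\substack{g\in\Nns/H\\g\notin H}}F'(g)+2[G:H]\sum_{k\geq0}p^{-2-k}\bigl(F_{A_1/p^{2+k}}-F_{A_0/p^{2+k}}\bigr)(\tau_k)=0.
\]
By Lemma~\ref{mono}, the two sums together contribute at most $O(p^{-2})+O^*([\Nns:H]A_1/V)$. The last term is $O^*(1/A_0)$ by Lemma~\ref{counts}. This proves the lemma for $A=A_1$. Finally $F_A(1)\geq F_{A_1}(1)-o(1)$, again by Lemma~\ref{mono}.
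\end{proof}

\begin{prop}\label{NS}
For $M$ large, case {\rm(N)} does not occur.
\end{prop}

\begin{proof}
Take $A:=A_0$ if $|H|\leq M^{\delta/2}$, and $A:=|H|A_0$ otherwise. In the second case $H\subset\Nns$ and $p\to\infty$, so Lemma~\ref{tail} applies. In both cases
\[
|H|/A\leq M^{-\delta/2},\qquad F_A(1)\geq F(1)-o(1),\qquad B:=Np^2/A\geq A_0.
\]

Let $\phi$ be the characteristic function of $\Z_p+pM_2(\Z_p)$. Then $\widehat\phi=p^{-3}\one_{p^{-1}L}$, where $L:=\{x\in M_2(\Z_p):\tr x\equiv0\bmod p\}$. The elements of $L\cap\GL_2(\Z_p)$ are the lifts of the $p^2$ involutions of $G$. Give $\GL_2(\Z_p)$ volume $|G|$, and let $\lambda_k$ be the image of the Haar measure on $\{x\in L:\nu(x)=p^k\}$. Proposition~\ref{identity} reads
\begin{equation}\label{idN}
F_A(1)+|G|\sum_{k\geq0}p^{-2-k}F_{A/p^{2+k}}(\tau_k)=\frac1p\sum_{\substack{g\in G\\\text{involution}}}F_B(g)+\frac1p\sum_{k\geq1}p^{-k}F_{B/p^k}(\lambda_k).
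\end{equation}

We claim that the second term on the left is at least $-o(1)$. By~\eqref{trivial} we may keep only the $k$ with $p^{2+k}\leq AM^\delta$. If there are any, they satisfy $p^{1+k}\ll M^{2\delta}$, and then $N\gg M^{1-2\delta}$. Since $|G|/(p^2V)\preceq1/N$, an error $O(M^{1/5}/V)$ in the value at $\tau_k$ is then harmless. We have $A/p^{2+k}\leq A_0$, so Lemma~\ref{mono} lets us replace $F_{A/p^{2+k}}$ by $F$ at a cost of
\[
\sum_k|H|p^{-2-k}\,\theta(A/p^{2+k})+o(1).
\]
This is $o(1)$. Indeed $\theta(A/p^{2+k})=o(1)$ when $p^{2+k}\leq M^{\delta/2}$, and the other terms have total weight $o(1)$ because $|H|\ll p$.

The measure $\tau_k^*\tau_k$ is the sum of $\sigma_k\tau_0$ and a measure which gives $U_p$ no mass. So Lemma~\ref{ampl} for $\alpha=\lambda\tau_0+\lambda^{-1}\tau_k$, where $\lambda^4=\sigma_k$, together with Lemma~\ref{mono}, gives
\[
F(\tau_k)\geq-\sqrt{\sigma_k}\,F(\tau_0)-O(M^{1/5}/V).
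\]
As $\sum_{k\geq1}p^{-k}\sqrt{\sigma_k}<1$, the claim follows from~\eqref{tau0}. The left side of~\eqref{idN} is therefore at least $F(1)-o(1)$.

On the right we use Lemma~\ref{mono}. The mass of $\lambda_k$ is at most $2|G|p^k$, so the error terms add up to $O^*(pB/V)=O^*(|H|/A)=o(1)$. For an involution $g\in H$ we have $F_B(g)=F_B(1)\leq F(1)+o(1)$. For all other terms we take $B'=0$, noting that $\lambda_k(U_p)$ is $|H|$ for $k$ even and $0$ for $k$ odd. If $H$ contains $\iota$ involutions, we obtain
\[
\Bigl(1-\frac\iota p\Bigr)F(1)\leq\frac{|H|}{p^3-p}+o(1).
\]

A proper subgroup of $\Nns$ has $\iota\leq(p+3)/2$. The groups $A_4$ and $S_4$ have $\iota\leq9$. The group $A_5$ has $\iota=15$, and it does not embed in $G$ for $p=13$ or $17$. So always $\iota/p\leq4/5$, and the left side is at least $1/25-o(1)$ by Lemma~\ref{ampl}. But $|H|/(p^3-p)<1/30$, a contradiction.
\end{proof}

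\begin{rem}
The group $\Nns$ contains $p+2$ involutions, so the argument says nothing about it. This reflects the fact that all the newforms involved then have root number $-1$.
\end{rem}

\section{Runge's method and end of proof of Theorem~\ref{main}}\label{sec:runge}

It remains to treat case (S) with $N\leq\sqrt p$, so that $p$ is large. Let $C_1$ and $C_2$ be the two subgroups of order $p$ of $E$ permuted by $H$. We use the same names for their images in each $E_m$. The divisor
\[
\mathcal D:=\sum_{m\mid N}\bigl((E_m,C_1)+(E_m,C_2)\bigr)
\]
on $X_0(p)$ is defined over $\Q$. It does not change if another of the curves $E_m$ is chosen as $E_1$.

\begin{lem}\label{integral}
For $p$ large, the $j(E_m)$ are algebraic integers.
\end{lem}

\begin{proof}
Suppose not, and embed $\Qb$ in some $\Qb_\ell$ so that the $E_m$ are Tate curves. Choose $E_1$ so that its parameter $q$ has the least valuation. Then $E_m$ has parameter $q^m$, and $\Gal(\Qb_\ell/\Q_\ell)$ permutes the two points $(E_1,C_i)$. Each $C_i\subset E_1$ is either $\mu_p$ or is generated by some $t_i$ with $t_i^p=q$. In the second case, the Atkin--Lehner involution $w_p$ takes $(E_m,C_i)$ to the point with parameter $t_i^m$ in the residue disc of the cusp $\infty$.

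Let $f=\sum a_kq^k$ be a newform of weight $2$ on $\Gamma_0(p)$ with $L(f,1)\neq0$. Then $w_pf=-f$, and $A_f(\Q)$ is finite by~\cite{kl}. So the $\ell$-adic abelian logarithm attached to $f$ vanishes on $J_0(p)(\Q)$. On the residue disc of $\infty$ it is given by $\varphi(q):=\sum a_kq^k/k$. We evaluate it on $\mathcal D-(\deg\mathcal D)\infty$.

If neither $C_i$ is $\mu_p$, we get $\sum_m(\varphi(t_1^m)+\varphi(t_2^m))=0$. Here $t_2=\zeta t_1$ for a primitive $p$-th root of unity $\zeta$, and $t_1+t_2$ and $t_1t_2$ lie in $\Q_\ell$. As $1+\zeta$ is a unit, $v_\ell(t_1)=v_\ell(t_1+t_2)$ is a positive integer. Also $\zeta+\zeta^{-1}\in\Q_\ell$, so $\ell\neq2$. Then $t_1+t_2$ has smaller valuation than every other term of the sum, which is absurd.

So one of the $C_i$ is $\mu_p$, and $\sum_m(\varphi(t^m)-\varphi(t^{pm}))=0$ for some $t\in\ell\Z_\ell$. The term $t$ dominates unless $\ell=2$ and $v_2(t)=1$. In that case reduction modulo $4$ gives $a_2\equiv1\pmod2$. This applies to all conjugates of $f$. Hence $(a_2-1)/2$ is an algebraic integer whose conjugates lie in $(-2,1)$, since those of $a_2$ lie in $[-2\sqrt2,2\sqrt2]$. By Kronecker's theorem it is $0$, $-1$ or $(-1\pm\sqrt5)/2$.

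Thus $T_2$ has at most four eigenvalues on the newforms with $L(f,1)\neq0$. The images of the winding element under $T_1,T_2,T_4,T_8,T_{16}$ are then linearly dependent. But by~\cite[Proposition~3]{mer}, for fixed $k$ and large $p$, its images under $T_1,\dots,T_k$ are linearly independent over $\Q$.
\end{proof}

\begin{prop}\label{runge}
For $p$ large, $h(P)\ll N\sqrt p$.
\end{prop}

\begin{proof}
Let $u(E,C):=\Delta(E/C)/\Delta(E)$, where the discriminants are computed with differentials that correspond under the isogeny. This is a modular unit on $X_0(p)$ defined over $\Q$. At a point with integral $j$-invariant, its value is an algebraic integer dividing $p^{12}$. By Lemma~\ref{integral},
\begin{equation}\label{unit}
0\leq\log|u(\mathcal D)|\leq24\cdot2^{\omega(N)}\log p.
\end{equation}

Embed $\Qb$ in $\C$ and represent each $E_m$ in the standard fundamental domain. Choose $E_1$ so that its representative $z$ has the least imaginary part $y$. All the imaginary parts are at most $Ny$, and the conjugates of $j(E)$ are among the $j(E_m)$. So it is enough to show that $y\ll\sqrt p$.

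We may assume $y>N$. By minimality, $E_m$ then corresponds to $mz$. According as $C_i$ is generated by $1/p$ or by some $(z+a)/p$, the value $u(E_m,C_i)$ is $p^{12}\Delta(pmz)/\Delta(mz)$ or $\Delta(m(z+a)/p)/\Delta(mz)$. We have $\log|\Delta(z')|=-2\pi\im z'+O(1/\im z')$ on $\Hcal$. So $\log|u(E_m,C_i)|$ equals, respectively,
\[
-2\pi my(p-1)+O(\log p)\qquad\text{or}\qquad2\pi my(1-1/p)+O(p/y).
\]
At most one $C_i$ is of the first kind. Hence the sum over $i=1,2$ has a main term of size at least $my$, whose sign does not depend on $m$. Now~\eqref{unit} gives $y\ll p/y+\log p$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{BS} and~\ref{NS}, for $M$ large we are in case (S) with $N\leq\sqrt p$. Lemma~\ref{isogeny} and Proposition~\ref{runge} give $p\sqrt N\preceq N\sqrt p$. Hence $p\preceq N\leq\sqrt p$, which bounds $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
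Only finitely many triples $(N,p,H)$ remain, and a point of $X_U$ determines an isogeny class. So it suffices to show that $X_U(\Q)$ is finite when $p\geq17$, and we may assume that $X_U$ is geometrically connected.

Let $U_0$ be the group attached to $(1,p,H)$. An infinite-dimensional unramified representation of $\PGL_2(\Q_\ell)$ has a non-zero vector fixed by the stabiliser of an edge. So $\Pic^0(X_{U_0})$ is an isogeny factor of the jacobian of $X_U$. In case (B) this factor is $J_0(p)$, which has a non-zero quotient with finitely many rational points~\cite{maz77}. In the other cases $p\nmid|H|$, and the components of $X_{U_0}$ have genus at least $2$ by the tables of~\cite{cp}. Faltings's theorem then applies to $X_U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{elkies}]
A rational point of $X_0^*(m)$ which is neither a cusp nor a CM point gives a $\Q$-curve, together with a $G_\Q$-stable path of length $v_\ell(m)$ in the tree at each $\ell$. At $p$ the midpoint of this path is a fixed vertex, and its two neighbours on the path are permuted. So some central curve in the isogeny class has image in the normaliser of a split Cartan subgroup modulo $p$. By Corollary~\ref{finite} there are finitely many such classes. For each of them, Serre's open image theorem~\cite{ser72} bounds $m$.
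\end{proof}

\appendix
\section{The proof of Lemma~\ref{green}}\label{app}

Let $M':=\operatorname{lcm}(15,M)$, a squarefree integer. Let $Y'$ be the curve attached to $\Gamma(M')$, and $n'$ the degree of $j$ on $Y'$. Thus $Y$ is a quotient of $Y'$. We work over a large number field, and sums over its places $v$ carry the usual normalising weights. At finite places we use Berkovich analytifications. We refer to~\cite{cl,zh} for potential theory and adelic metrics.

\subsection{Green functions}
On $\mathbb P^1$ consider the uniform probability measure on $|j|=1$ if $v$ is archimedean, and the Dirac mass at the Gauss point otherwise. Let $\mu_v$ be its pull-back to $Y$, divided by $n$. Let $g_v(x,y)$ be the symmetric Green function of $\mu_v$, with singularity $-\log|x-y|_v$ and with $\int g_v(x,\cdot)\,d\mu_v=0$. Define $\mu'_v$ and $g'_v$ on $Y'$ in the same way. By uniqueness, $g_v(x,y)$ is the sum of $g'_v(x',y')$ over the $n/n$-normalised fibre, that is, over the $n'/n$ points $x'$ above $x$ counted with multiplicity, for a fixed $y'$ above $y$. Likewise
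\begin{equation}\label{push}
g_v(x,j^*t)=-\log|j(x)-t|_v+\log^+|j(x)|_v+\log^+|t|_v.
\end{equation}

For divisors of degree zero with disjoint supports, the N\'eron--Tate pairing is $-\sum_vg_v$. Apply this to $x-j^*s/n$ and $y-j^*t/n$ for generic $s$ and $t$. By~\eqref{push} and the product formula,
\begin{equation}\label{neron}
\langle x,y\rangle=\frac{h(x)+h(y)}n-\sum_vg_v(x,y)\qquad(x\neq y).
\end{equation}
Part (1) of Lemma~\ref{green} therefore follows from the next lemma.

\begin{lem}\label{lower}
We have $g_v\geq-b_v$, where $b_v\ll(\log M)/n$ for $v$ archimedean, $b_v\ll(\log\ell)/n$ for $v\mid\ell\mid M'$, and $b_v=0$ otherwise. For $v$ finite, also $|g_v(x,\zeta)|\leq b_v$ for all $x$ and all $\zeta\in\operatorname{supp}\mu_v$.
\end{lem}

\begin{proof}
It is enough to prove this on $Y'$, with $n'$ in place of $n$. By the maximum principle in each variable, we may assume that both points lie in the support of $\mu'_v$.

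Let $v$ be archimedean. Let $k_t$ be the heat kernel of $\Gamma(M')\backslash\Hcal$, whose area is $\pi n'/3$. The hyperbolic Green function is
\[
g^{\rm hyp}=2\pi\int_0^\infty\Bigl(k_t-\frac3{\pi n'}\Bigr)dt.
\]
On $|j|=1$, the value $k_2(x,x)$ is at most the corresponding value in level one, so it is bounded. Selberg's bound $\lambda_1\geq3/16$ from~\cite{sel} then shows that the integrand is $O(e^{-3t/16})$ for $t\geq2$. We use this for $t\geq2+6\log n'$, and the positivity of $k_t$ for smaller $t$. This gives $g^{\rm hyp}\geq-O((\log M)/n')$ on $|j|=1$.

At the cusps $g^{\rm hyp}$ grows only like $\log\im z$ (see~\cite{bru}). Hence
\[
g'_v(x,y)=g^{\rm hyp}(x,y)-a(x)-a(y)+\int a\,d\mu'_v,\qquad a(x):=\int g^{\rm hyp}(x,\cdot)\,d\mu'_v.
\]
The function $n'a$ is pulled back from a fixed function in level one, so $a=O(1/n')$ on $|j|=1$. This settles the archimedean case.

If $v\nmid M'$ is finite, then $Y'$ has good reduction, the support of $\mu'_v$ is a single point, and there is nothing to prove. Let $v\mid\ell\mid M'$. By~\cite[10.9.1, 13.7.6]{km}, the special fibre of the model of $Y'$ over $\Z[\zeta_{M'}]$ is reduced. It has $\ell+1$ components, permuted doubly transitively by $\mathrm{SL}_2(\F_\ell)$, and the cusps reduce to distinct smooth points with parameter $q^{1/M'}$. So $\mu'_v$ is uniform on $\ell+1$ points $\zeta_0,\dots,\zeta_\ell$. By symmetry and the normalisation, there is a number $a$ with $g'_v(\zeta_i,\zeta_i)=\ell a$ and $g'_v(\zeta_i,\zeta_k)=-a$ for $i\neq k$.

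To compute $a$, consider $u:=\Delta(\ell z)/\Delta(z)$. Its zeros, of total order $e:=n'(\ell-1)/(\ell+1)$, are the cusps on one component, say that of $\zeta_0$. Its poles are shared equally among the other components. Its $q$-expansions show that $|u(\zeta_0)|=1$ and $|u(\zeta_1)|=\ell^{12}$. Since $\log|u|+g'_v(\dv u,\cdot)$ is constant,
\[
12\log\ell=g'_v(\dv u,\zeta_0)-g'_v(\dv u,\zeta_1)=ea(\ell+1)^2/\ell.
\]
Thus $0<\ell a\ll(\log\ell)/n'$.
\end{proof}

\subsection{The height as a function on the curve}
The function $x\mapsto|x|^2$ is the height attached to a semipositive adelic $\Q$-line bundle $\Ncal_Y$ on $Y$, pulled back from a symmetric ample bundle on the jacobian with its canonical metrics. Its class is $K_Y+2(\text{cusp})$, of degree $2g_Y$. Define $\Ncal_X$ in the same way. The bundle $d\Ncal_Y-\pi^*\Ncal_X$ is also semipositive, because it comes from the non-negative quadratic form $d|\cdot|^2-|\pi_*\cdot|^2$ on the jacobian of $Y$.

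For a semipositive adelic bundle $\Lcal$ on $Y$, put
\[
I_{\Lcal,v}(x):=\int g_v(x,\cdot)\,c_1(\Lcal)_v,\qquad I_\Lcal:=\sum_vI_{\Lcal,v}.
\]
For a rational section $s$ of $\Lcal$, the Poincar\'e--Lelong formula gives
\begin{equation}\label{PL}
-\log\|s(x)\|_v=g_v(x,\dv s)-I_{\Lcal,v}(x)+\text{constant}.
\end{equation}
Sum over $v$, use~\eqref{neron}, and compare with a cusp $x_0$. For $\Lcal=\Ncal_Y$ or $\pi^*\Ncal_X$, whose heights vanish at the cusps, we get
\begin{equation}\label{height}
h_\Lcal(x)=\frac{\deg\Lcal}n\,h(x)-\langle\Lcal,x\rangle-I_\Lcal(x)+I_\Lcal(x_0).
\end{equation}

Lemma~\ref{lower} gives $I_\Lcal\geq-O(\deg\Lcal\cdot(\log M)/n)$ for every semipositive $\Lcal$. We prove below that
\begin{equation}\label{upper}
I_{\Ncal_Y}\leq O(\log M).
\end{equation}
Then $I_{\Ncal_Y}=O(\log M)$. Applying the lower bound to both $\pi^*\Ncal_X$ and $d\Ncal_Y-\pi^*\Ncal_X$ also gives $I_{\pi^*\Ncal_X}=O(d\log M)$. The class of $\Ncal_Y$ is cuspidal, and $\deg\pi^*\Ncal_X/n=2g_X/V$. So parts (2) and (3) of Lemma~\ref{green} follow from~\eqref{height}.

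\begin{proof}[Proof of~\eqref{upper}]
Write $I_v:=I_{\Ncal_Y,v}$.

\emph{Archimedean places.} The measure $c_1(\Ncal_Y)_v$ is twice the Bergman measure. Its density at a point, with respect to hyperbolic area, is a constant times the largest pointwise squared norm of a holomorphic differential of $L^2$-norm one. This is $O(1)$ where the injectivity radius is bounded below. As $Y$ has no elliptic points, that covers everything except the regions $y\geq w$ at cusps of width $w$, where $y$ is the imaginary part in the standard fundamental domain. There the Fourier expansion gives the bound $O((y/w)^2e^{-4\pi y/w})$.

Since $w\leq M'$, it follows that $c_1(\Ncal_Y)_v\ll j^*\beta$, where $\beta$ is the measure $\min(1,(M'/y)^2)\,dx\,dy/y^2$ on the $j$-line. As $g_v+b_v\geq0$, we get
\[
I_v(x)\ll\int g_v(x,j^*t)\,d\beta(t)+nb_v.
\]
By~\eqref{push}, the mean of $g_v(x,j^*t)$ over a horocycle of height $y\geq2$ is at most $2\pi y+O(1)$, and the region $y\leq2$ contributes $O(1)$, uniformly in $x$. Hence $I_v\leq O(\log M)$.

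\emph{Finite places.} Metrise the canonical bundle $\omega$ of $Y$ by adjunction: for a local parameter $t$,
\[
\log\|dt\|(x):=\lim_{y\to x}\bigl(\log|t(y)-t(x)|+g_v(x,y)\bigr).
\]
Both $g_v$ and the canonical metric of the Poincar\'e bundle induce N\'eron's local pairing. So the metrics they define on the diagonal bundle of $Y\times Y$ differ by metrics pulled back from the two factors, with curvature $\mu_v$. Restriction to the diagonal gives $c_1(\omega)_v=c_1(\Ncal_Y)_v-2\mu_v$.

The section $\Theta:=\Delta(q)(dq/q)^6$ of $\omega^{\otimes6}$ vanishes to order $w-6$ at a cusp of width $w$, and nowhere else. Its divisor is effective of degree at most $n$. By~\eqref{PL},
\[
\varrho(x):=\log\|\Theta\|(x)+g_v(x,\dv\Theta)=6I_v(x)+\text{constant}.
\]
Let $\mathcal U$ be the connected component of the complement of $\operatorname{supp}\mu_v$ which contains $x$.

Suppose that $\mathcal U$ contains a cusp $x_1$, of width $w$. Then $\mathcal U$ is the quotient of a cuspidal residue disc of $Y'$ by a group of translations. So it is an open disc with parameter $t=q^{1/w}$ and a single boundary point $\zeta$. On it $g_v(x,y)=-\log|t(x)-t(y)|+g_v(\zeta,\zeta)$, and $\Theta$ is a unit times $w^6t^{w-6}(dt)^6$. Hence $\varrho$ is constant on $\mathcal U$, and by Lemma~\ref{lower} its value is $6\log|w|_v+O(nb_v)$. By continuity, $I_v(x_1)=I_v(\zeta)\leq2g_Yb_v$.

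Suppose that $\mathcal U$ contains no cusp. Choose $m\in\{3,5\}$ prime to $v$. Then $\mathcal U$ maps into a non-cuspidal residue disc of the fine moduli curve of level $m$. Let $t$ be a parameter on that disc. By the Kodaira--Spencer isomorphism, $\Theta$ is a unit times $(dt)^6$. The function $y\mapsto-\log|t(y)-t(x)|-g_v(x,y)$ is superharmonic on $\mathcal U$, and at least $-b_v$ at the boundary. So $\log\|dt\|(x)\leq b_v$. For each cusp $x_1$, the value $g_v(x,x_1)$ equals the value at the boundary point of the disc of $x_1$, so it is at most $b_v$. Thus $\varrho(x)\leq(n+6)b_v$.

Comparing $\varrho(x)$ with its value at a cusp, we find in both cases that $I_v(x)\leq O(nb_v-\log|M'|_v)$. Summing over $v$ proves~\eqref{upper}.
\end{proof}

\end{document}
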